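\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thr}{Theorem}
\renewcommand{\thethr}{\Alph{thr}}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\OO}{\mathcal O}
\newcommand{\hO}{\widehat{\mathcal O}}
\newcommand{\hT}{\widehat{\Theta}}
\newcommand{\FF}{\mathcal F}
\newcommand{\EE}{\mathcal E}
\newcommand{\MM}{\mathcal M}
\newcommand{\RR}{\mathcal R}
\newcommand{\mm}{\mathfrak m}
\newcommand{\nn}{\mathfrak n}
\newcommand{\Log}{\mathrm{Log}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ad}{\mathrm{ad}}
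\DeclareMathOperator{\lead}{lead}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Convergent normal forms of foliations]{Convergent normal forms of foliations on $(\C^2,0)$ with arbitrary desingularization tree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct convergent normal forms for all germs of holomorphic foliations on $(\C^2,0)$ whose desingularization contains a hyperbolic or nodal point, a dicritical component or a tangent saddle-node. A normal form is the sum of a finite jet and finitely many terms $s_i(f_i)\eta_i$, where $f_i$ and $\eta_i$ are polynomial and $s_i$ is a free convergent series in one variable. The series $s_i$ are unique unless the foliation is defined by a closed meromorphic form. The same terms give an analytic versal deformation. We also obtain unique convergent normal forms, with free parameters, when the desingularization contains a saddle satisfying the Brjuno condition.
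\end{abstract}

\keywords{convergent normal form, analytic classification, versal deformation}

\maketitle

\section*{Introduction and Preliminaries}

A germ of singular holomorphic foliation $\FF$ on $(\C^2,0)$ is given by a holomorphic $1$-form $\omega$ with an isolated zero. A \emph{desingularization} of $\FF$ is a non-empty composition of blowing-ups after which all singular points are reduced and each component of the exceptional divisor is either invariant or everywhere transverse to the foliation (\emph{dicritical}). We say that $\FF$ is of \emph{Poincar\'e type} if some desingularization contains at least one of the following:
\begin{itemize}
\item[(a)] a singular point with non-zero eigenvalues whose ratio is not a negative real number;
\item[(b)] a dicritical component;
\item[(c)] a saddle-node whose weak separatrix lies in the divisor.
\end{itemize}
One non-real Camacho--Sad index is thus enough. Nothing is required of the dual tree, of the separatrices or of the other singular points. For instance, if $g_1\cdots g_m=0$ is any reduced curve with $m\geq2$ branches and $\alpha\in\C^m$ is generic, then $g_1\cdots g_m\sum\alpha_i\,dg_i/g_i$ and all its perturbations of high order are of Poincar\'e type.

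As in \cite{Tr1}, we call $\omega$ and $\omega'$ \emph{strictly equivalent} if
$$(1+\delta)\,\phi^*\omega=\omega',\qquad D\phi(0)=\mathrm{Id},\quad\delta(0)=0.$$
The equivalence is analytic or formal according to the nature of $\phi$ and $\delta$. A \emph{symmetry} of $\omega$ is a formal vector field $Y$ such that $\omega\wedge\mathcal L_Y\omega=0$ and $\omega(Y)\neq0$. It is \emph{strict} if its $1$-jet is zero.

\begin{thr}\label{A}
Let $\omega$ define a foliation of Poincar\'e type. There exist integers $k,n$, polynomials $f_1,\dots,f_n$ vanishing at $0$ and polynomial $1$-forms $\eta_1,\dots,\eta_n$ such that the family
$$\omega_s=j^k\omega+\sum_{i=1}^ns_i(f_i)\,\eta_i,\qquad s=(s_1,\dots,s_n)\in\C\{z\}^n,$$
has the following properties.
\begin{itemize}
\item[(i)] Every holomorphic $1$-form with the same $k$-jet as $\omega$ is strictly analytically equivalent to some $\omega_s$.
\item[(ii)] If $\omega$ has no strict symmetry, then $\omega_s$ and $\omega_{s'}$ are strictly formally equivalent only when $s=s'$.
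\end{itemize}
There is never a strict symmetry in case \textup{(a)}. In the other cases a symmetry can exist only if $\FF$ is defined by a closed meromorphic $1$-form.
\end{thr}

The strict analytic classification therefore splits into a finite dimensional algebraic problem, the equivalence of $k$-jets, and $n$ functional moduli which are subject to no constraint except convergence. The same terms describe all deformations of $\omega$, including those which split the singular point.

\begin{thr}\label{B}
With the same notation, there exist polynomial $1$-forms $\theta_1,\dots,\theta_m$ such that every holomorphic deformation $\omega^t$ of $\omega=\omega^0$, with any number of parameters $t$, satisfies
$$(1+\delta^t)(\Phi^t)^*\omega^t=\omega+\sum_{i=1}^ns_i(f_i,t)\,\eta_i+\sum_{j=1}^mc_j(t)\,\theta_j.$$
Here $\Phi^t-\id$, $\delta^t$, $s_i$ and $c_j$ are holomorphic germs in all their variables and vanish for $t=0$. If $\omega$ has no symmetry, the functions $s_i$ and $c_j$ are unique.
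\end{thr}

At an irrational saddle, the free parameters can be read on the local first integral. A \emph{half-line} of $\Z^2$ is a set $\gamma+\N\gamma'$ with $\gamma'\neq0$.

\begin{thr}\label{C}
Assume that a desingularization of $\omega$ contains a saddle whose ratio of eigenvalues is an irrational Brjuno number. Then $\omega$ has no strict symmetry, and either the conclusions of Theorems \ref{A} and \ref{B} hold for $\omega$, or the following is true.

There exist integers $r\leq k$ and coordinates $(u,v)$ at an infinitely near point in which every holomorphic form $\omega'$ with the same $r$-jet as $\omega$ has a unique first integral $u^{\alpha_1}v^{\alpha_2}\exp K_{\omega'}$, with $\alpha_1,\alpha_2$ fixed, $K_{\omega'}\in\C\{u,v\}$ and $K_{\omega'}(0)=0$. There exist disjoint sets $\Delta,\Delta'\subset\N^2$, the second a finite union of half-lines, such that, calling $\omega'$ \emph{normal} when $K_{\omega'}-K_\omega$ has no monomial with exponent in $\Delta$:
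\begin{itemize}
\item[(i)] every holomorphic form with the same $k$-jet as $\omega$ is strictly analytically equivalent to a normal one;
\item[(ii)] two normal forms which are strictly formally equivalent define the same foliation;
\item[(iii)] taking the part of $K_{\omega'}-K_\omega$ supported by $\Delta'$ is a bijection from the normal foliations onto the convergent series supported by $\Delta'$.
\end{itemize}
\end{thr}

The germs left out are the non-dicritical ones whose reduced singular points are all resonant saddles, non-Brjuno saddles or saddle-nodes with transverse weak separatrix. They include the cusps $d(y^2-x^3)+\cdots$, and we prove nothing about them. Some restriction is needed. Our theorems imply that formally equivalent germs are analytically equivalent, and this fails for each of these three kinds of points \cite{MR1,MR2,PY}. For cusps, the known normal form is in general divergent \cite{CDS}.

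Unique formal normal forms were found for generic homogeneous singularities by Ortiz-Bobadilla, Rosales-Gonz\'alez and Voronin \cite{ORV2}, who proved convergence in multiplicity two \cite{ORV3}. Truong \cite{Tr1} extended the formal result to generic topologically quasi-homogeneous foliations, and that paper is our starting point. Convergent normal forms are also known for classes of foliations which are regular after one blowing-up \cite{ORV1,CG}, and for nilpotent singularities analogous to a focus or a node \cite{SZ}. For general trees one has Loray's preparation theorem \cite{Lor}, which gives no uniqueness, and the complete invariants of \cite{Tr2} when no index is rational. Universal equisingular families are studied in \cite{Mat} for unfoldings, in \cite{MS} formally and in \cite{MMS} topologically. To our knowledge, neither unique convergent normal forms nor analytic versal deformations were available for general trees.

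We replace the quasi-homogeneous degree by an irrational valuation centered at one point of the divisor, and the monomials by products of MacLane's key polynomials \cite{Mac}. In this basis the homological operator is almost diagonal, and for a foliation of Poincar\'e type its inverse gains one derivative. That such a gain forces convergence is the principle of Poincar\'e's linearization theorem and of Stolovitch's big denominators \cite{Sto}. The use of weighted $\ell^1$ norms to compare an operator with its initial part comes from Grauert's division theorem; see \cite{HM}.

\section{Desingularization and monomial charts}

Put $\OO=\C\{x,y\}$ and $\hO=\C[[x,y]]$. Let $\mm$ be the maximal ideal of $\hO$ and $\hT=\hO^2$ the module of formal vector fields. We replace $\omega$ by the vector field $X$ such that $\omega=i_X(dx\wedge dy)$, and we write $X\wedge Y=\det(X,Y)=\omega(Y)$. Strict equivalence of forms amounts to a relation $(1+\delta)\phi^*X=X'$ of the same kind. The components of $X$ are coprime, so $X\wedge Y=0$ if and only if $Y\in\hO X$.

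For coordinates $(u,v)$ at a point of the divisor, let $\RR=\C[[u,v]]$, with maximal ideal $\nn$, and let $\Log=\RR\,u\partial_u\oplus\RR\,v\partial_v$. For $\gamma=(i,j)\in\Z^2$ write $U^\gamma=u^iv^j$ and $|\gamma|=|i|+|j|$. To a linear form $\ell(i,j)=\ell_1i+\ell_2j$ we associate $D_\ell=\ell_1u\partial_u+\ell_2v\partial_v$, so that $D_\ell U^\gamma=\ell(\gamma)U^\gamma$. Functions and vector fields are identified with their pull-backs.

Let $P$ be a point as in (a) or (c), a generic point of a dicritical component, or a saddle with irrational ratio. Choose $(u,v)$ at $P$ such that $\{u=0\}$ lies in the divisor. At a singular point we take the two separatrices as axes, $\{u=0\}$ being the weak one in case (c). In case (b) we take for $v$ a first integral. The divisor is contained in $\{uv=0\}$ and $X$ has no zero outside it. Hence
\begin{equation}\label{init}
X=U^e(D_\ell+X^+),\qquad e\in\Z^2,\quad X^+\in\nn\Log\ \text{ convergent},
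\end{equation}
where $\ell(i,j)$ is a non-zero multiple of $i+\lambda j$. Here $\lambda=0$ in cases (b) and (c). Otherwise $\lambda\notin\Q$ is the ratio of the eigenvalues, and $\ell$ is injective on $\Z^2$. We take for $x$ a generic linear form, so that near $P$ it vanishes only on the divisor.

Fix a \emph{weight}, that is, a linear form $w$ on $\Z^2$ such that $w(1,0)$ and $w(0,1)$ are positive and rationally independent. For $0\neq h\in\RR[1/uv]$, let $\lead(h)$ be the exponent of least weight in $h$. Put $\nu(h)=w(\lead h)$ and $\nu(0)=\infty$. Let $\Gamma$ be the semigroup of leading exponents of the non-zero elements of $\C[x,y]$.

If we blow up $P$, exactly one of the two standard charts has coordinates of positive weight. Passing to this chart is a change of basis of $\Z^2$ which enlarges the quadrant $\N^2$. It preserves $w$, $\nu$, $\lead$ and \eqref{init}. Iterating is the continued fraction algorithm, so any given exponent of positive weight eventually lies in the open quadrant. Consequently any given non-zero $h\in\C\{u,v\}$ eventually becomes $U^{\lead h}$ times a unit.

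\begin{lemma}\label{chart}
There exist polynomials $f,y_0,\dots,y_{d-1}$, a basis $(\tau,\beta)$ of $\Z^2$ and integers $c_0,\dots,c_{d-1}\geq0$, distinct modulo $d$, such that after finitely many blowing-ups as above and multiplication of $u,v$ by units:
\begin{itemize}
\item[(i)] $x=U^{d\tau}$, $f=U^\beta$ and $y_l=U^{c_l\tau}(1+\varepsilon_l)$ with $\varepsilon_l\in\nn$;
\item[(ii)] the products $x^if^jy_l$ form a basis of $\C[x,y]$, and $\Gamma=\Sigma\tau+\N\beta$, where $\Sigma=\bigcup_l(c_l+d\N)$ is a semigroup with finite complement in $\N$;
\item[(iii)] $\tau$ and $\beta$ lie in the open quadrant, $uv$ divides $x$ and $y$, and $dx\wedge dy$ is a unit times $U^\kappa\frac{du}u\wedge\frac{dv}v$ for some $\kappa\in\N^2$.
\end{itemize}
\end{lemma}

\begin{proof}
Blowing-ups are birational, so $u$ and $v$ can be approximated to any order by rational functions of $x,y$. Hence $\Gamma$ generates $\Z^2$, and $\nu$ is a real valuation of rational rank two centered at the origin. For such a valuation, the theory of key polynomials (\cite{Mac}, \cite[Chapter 2]{FJ}) gives polynomials $F_0=x$, $F_1=y$, \dots, $F_m$ with the following properties. For $1\leq j<m$, the value $\nu(F_j)$ has finite order $d_j$ modulo $\Z\nu(F_0)+\dots+\Z\nu(F_{j-1})$, and $F_{j+1}$ is monic in $y$ of degree $d_1\cdots d_j$. Moreover $\nu(F_m)\notin\Q\,\nu(x)$.

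Put $f=F_m$, $\beta=\lead f$ and $d=d_1\cdots d_{m-1}$. Let the $y_l$ be the products $F_1^{a_1}\cdots F_{m-1}^{a_{m-1}}$ with $0\leq a_j<d_j$. The $f^jy_l$ are monic in $y$ and their degrees take each value once, so the $x^if^jy_l$ form a basis. The exponents $\lead F_j$, $j<m$, generate a cyclic group $\Z\tau$ with $\lead x=d\tau$, and $\lead y_l=c_l\tau$ with the $c_l$ distinct modulo $d$. The elements of the basis thus have distinct leading exponents. This gives (ii), and shows that $(\tau,\beta)$ is a basis of $\Z^2$.

Now blow up until $\tau,\beta$ lie in the open quadrant and $x,y,f,y_l$ are monomials times units. The Jacobian vanishes only on the divisor, whence (iii). Since $d\tau$ and $\beta$ are independent, the units in $x$ and $f$ can be absorbed by multiplying $u$ and $v$ by units. This preserves \eqref{init}, with $\ell$ multiplied by a constant. Rescaling the $y_l$ gives (i).
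\end{proof}

\begin{notation}
We fix such a chart. For $\gamma\in\Gamma$, let $M_\gamma$ be the product $x^if^jy_l$ with leading exponent $\gamma$. Every $h\in\hO$ is uniquely a series $\sum_{\gamma\in\Gamma}h_\gamma M_\gamma$, and $\lead h$ is the index of least weight which occurs in it. The ideals $I_T=\{h\in\hO:\nu(h)\geq T\}$ define the $\mm$-adic topology. We call the chart \emph{elliptic} if $\ell$ does not vanish on $\mathcal C\setminus\{0\}$, where $\mathcal C=\R_{\geq0}\tau+\R_{\geq0}\beta$.
\end{notation}

\begin{lemma}\label{ell}
In cases \textup{(a)}, \textup{(b)} and \textup{(c)} the chart is elliptic.
\end{lemma}

\begin{proof}
In the initial coordinates at $P$, both $x$ and $f$ are divisible by $u$. In the corresponding basis, every non-zero point $(i,j)$ of $\mathcal C$ therefore has $i>0$ and $j\geq0$. Since $\lambda\notin\R_{<0}$, we get $i+\lambda j\neq0$.
\end{proof}

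\section{Norms associated with a monomial chart}

For $0<\rho<1$ and $h=\sum a_\gamma U^\gamma\in\RR[1/uv]$ put
$$|h|_\rho=\sum|a_\gamma|\rho^{w(\gamma)},\qquad\|h\|_\rho=\sum(1+|\gamma|)|a_\gamma|\rho^{w(\gamma)}.$$
Both norms are submultiplicative. A fixed convergent $h$ satisfies $\|h\|_\rho=O(\rho^{\nu(h)})$ as $\rho\to0$. For $Y\in\hT$, the norms and the order $\nu(Y)$ are the maximum, respectively the minimum, over the two components $Y(x),Y(y)$. Let $\OO_\rho=\{h\in\hO:|h|_\rho<\infty\}$.

\begin{lemma}\label{norm}
For small $\rho$ and $h=\sum h_\gamma M_\gamma\in\hO$, we have
$$\tfrac12\sum|h_\gamma|\rho^{w(\gamma)}\leq|h|_\rho\leq2\sum|h_\gamma|\rho^{w(\gamma)},$$
and likewise for $\|h\|_\rho$ with the factors $1+|\gamma|$. The space $\OO_\rho$ is a Banach algebra, and it embeds continuously in the bounded holomorphic functions on a neighborhood of $0\in\C^2$.
\end{lemma}

\begin{proof}
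Take $\rho$ so small that $\|\varepsilon_l\|_\rho\leq\frac12$ for all $l$. The upper bound follows. Let $S_T$ be the sum of the $|h_\gamma|\rho^{w(\gamma)}$ with $w(\gamma)\leq T$. Truncating at weight $T$ the identity
$$\sum h_\gamma U^\gamma=h-\sum h_\gamma(M_\gamma-U^\gamma)$$
gives $S_T\leq|h|_\rho+\frac12S_T$, which is the lower bound. The same argument applies to $\|\cdot\|_\rho$. So $\OO_\rho$ is isomorphic to a weighted space $\ell^1(\Gamma)$ and is complete. Finally, $M_\gamma/\rho^{w(\gamma)}$ is bounded independently of $\gamma$ on a neighborhood of $0$ where $|x|<\rho^{\nu(x)}$ and $|f|<\rho^{\nu(f)}$.
\end{proof}

From now on, $A$ denotes positive constants which depend only on $X$ and on the chart, and which may increase from line to line. A threshold $T$ is chosen large after them, and $\rho$ is chosen small last. The constants $C$, and those in $O(\cdot)$, do not depend on $\rho$. By Lemma \ref{chart}(iii), $\partial_x$ and $\partial_y$ are convergent elements of $U^{-\kappa}\Log$. Hence, for $\partial=\partial_x$ or $\partial_y$,
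\begin{equation}\label{der}
\nu(\partial h)\geq\nu(h)-A,\qquad|\partial h|_\rho\leq C\rho^{-A}\|h\|_\rho.
\end{equation}

\section{The initial part of the homological operator}

Consider the operator $Lg=X(g)-(\dv X)\,g$ on $\hO$. Differentiating $X\wedge Y$ along $X$ gives
\begin{equation}\label{hom}
L(X\wedge Y)=X\wedge[X,Y].
\end{equation}
Thus $Y$ is a symmetry if and only if $X\wedge Y$ is a non-zero element of $\ker L$. Put $\chi=e+\kappa$. By \eqref{init} and Lemma \ref{chart}(iii),
\begin{equation}\label{L}
L=U^e\big(D_\ell-\ell(\chi)+X^++h^+\big),\qquad h^+\in\nn\ \text{ convergent}.
\end{equation}
In all our cases the chart is elliptic or $\ell$ is injective on $\Z^2$. So there is $T_0$ such that $\ell(\gamma-\chi)\neq0$ for all $\gamma\in\Gamma$ of weight at least $T_0$. Therefore
\begin{equation}\label{leadL}
\lead(Lg)=\lead(g)+e\qquad\text{for }0\neq g\in I_{T_0}.
\end{equation}
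If the chart is elliptic, we can also require, for some $c>0$,
\begin{equation}\label{big}
|\ell(\gamma-\chi)|\geq c\,(1+|\gamma|)\qquad\text{for }\gamma\in\Gamma,\ w(\gamma)\geq T_0.
\end{equation}

\begin{lemma}\label{rays}
We have $e=p\tau+q\beta$ with $p\in\Sigma$ and $q\in\N$. The set $E=\Gamma\setminus(\Gamma+e)$ is the disjoint union of $p$ half-lines with step $\beta$ and $qd$ half-lines with step $d\tau$.
\end{lemma}

\begin{proof}
By \eqref{leadL} applied to high powers of $f$ and $x$, both $j\beta+e$ and $jd\tau+e$ lie in $\Gamma$ for large $j$. This gives $p\in\Sigma$ and $q\geq0$. A point $i\tau+j\beta$ of $\Gamma$ lies in $E$ if and only if either $j<q$, or $j\geq q$ and $i\notin\Sigma+p$. The first condition gives $qd$ half-lines. The second gives $p$ half-lines, because for $p>0$ the set $\Sigma\setminus(\Sigma+p)$ has one element in each class modulo $p$.
\end{proof}

We now define an approximate inverse of $Y\mapsto X\wedge Y$. The zero of $X$ is isolated, so there are an integer $\mu$ and vector fields $Y_x,Y_f$ with $X\wedge Y_x=x^\mu$ and $X\wedge Y_f=f^\mu$. Replace them by Taylor polynomials of high degree. Since $\mm\subset uv\RR$, we still have
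$$X\wedge Y_x\in x^\mu(1+\nn),\qquad X\wedge Y_f\in f^\mu(1+\nn).$$
Increase $T_0$ so that $i\geq\mu$ or $j\geq\mu$ whenever $M_\gamma=x^if^jy_l$ lies in $I_{T_0}$. Define a linear map $\sigma:I_{T_0}\to\hT$ term by term by
$$\sigma(M_\gamma)=\frac{M_\gamma}{f^\mu}\,Y_f\ \text{ if }j\geq\mu,\qquad\sigma(M_\gamma)=\frac{M_\gamma}{x^\mu}\,Y_x\ \text{ if }j<\mu.$$
Then
\begin{equation}\label{sig1}
X\wedge\sigma(M_\gamma)=U^\gamma(1+\varepsilon'_\gamma),
\end{equation}
where $\varepsilon'_\gamma$ ranges over a \emph{finite} set of convergent elements of $\nn$. In particular $\lead(X\wedge\sigma g)=\lead g$. By Lemma \ref{norm},
\begin{equation}\label{sig2}
\nu(\sigma g)\geq\nu(g)-A,\quad|\sigma g|_\rho\leq C\rho^{-A}|g|_\rho,\quad\|\sigma g\|_\rho\leq C\rho^{-A}\|g\|_\rho.
\end{equation}

\begin{notation}\label{not}
For $T\geq T_0$ put $T'=T+w(e)$ and $E_T=\{\gamma\in E:w(\gamma)\geq T'\}$. Let $\EE_T$ be the space of formal series in the $M_\gamma$, $\gamma\in E_T$. The set $E_T$ consists of $n=p+qd$ half-lines, with origins $\gamma_1,\dots,\gamma_n$. Put $f_i=f$ or $f_i=x$ according as the step is $\beta$ or $d\tau$, and let
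$$Y_i=\sigma(M_{\gamma_i}),\qquad\eta_i=i_{Y_i}(dx\wedge dy).$$
For $T$ large, $\sigma$ is given by the same rule all along each half-line. An element $s\in\EE_T$ is then the same thing as $n$ series $s_i\in\C[[z]]$, with
$$s=\sum s_i(f_i)M_{\gamma_i},\qquad\sigma s=\sum s_i(f_i)Y_i.$$
By Lemma \ref{norm}, the $s_i$ converge if $s\in\OO_\rho$.
\end{notation}

\section{Decomposition of vector fields in an elliptic chart}

In this section the chart is elliptic.

\begin{lemma}\label{div}
Every $h\in I_{T'}$ can be written uniquely as
$$h=L(X\wedge\sigma g)+X\wedge\sigma s,\qquad g\in I_T,\quad s\in\EE_T.$$
For small $\rho$ we have $\rho^{w(e)}\|g\|_\rho+|s|_\rho\leq C|h|_\rho$.
\end{lemma}

\begin{proof}
Denote the right hand side by $\Psi(g,s)$. Define $\Psi_0:I_T\times\EE_T\to I_{T'}$ term by term by
$$\Psi_0(M_\gamma,0)=\ell(\gamma-\chi)M_{\gamma+e},\qquad\Psi_0(0,M_\gamma)=M_\gamma.$$
By the definition of $E_T$, this map is bijective. By \eqref{big} and Lemma \ref{norm}, its inverse satisfies the stated estimate.

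Let $w_0=\min(\nu(u),\nu(v))>0$. By \eqref{L} and \eqref{sig1}, $(\Psi-\Psi_0)(M_\gamma,0)$ has order at least $w(\gamma+e)+w_0$ and norm at most $C(1+|\gamma|)\rho^{w(\gamma+e)+w_0}$. The constant is independent of $\gamma$, because only finitely many series $\varepsilon_l,\varepsilon'_\gamma$ occur. Similarly $(\Psi-\Psi_0)(0,M_\gamma)$ has order at least $w(\gamma)+w_0$ and norm at most $C\rho^{w(\gamma)+w_0}$. By \eqref{big} again, the endomorphism $B=(\Psi-\Psi_0)\Psi_0^{-1}$ of $I_{T'}$ satisfies
$$\nu(Bh)\geq\nu(h)+w_0,\qquad|Bh|_\rho\leq C\rho^{w_0}|h|_\rho.$$
Hence $\Psi^{-1}=\Psi_0^{-1}\sum_{j\geq0}(-B)^j$. The series converges formally, and also in operator norm for small $\rho$.
\end{proof}

\begin{corollary}\label{dec}
There is a linear map $Z\mapsto(Y,\delta,s)\in\hT\times\hO\times\EE_T$, defined for $Z\in\hT$ with $\nu(Z)\geq T'$, such that
$$Z=[X,Y]+\delta X+\sigma s.$$
Each of $Y$, $DY$, $\delta$, $s$, $\sigma s$ has order at least $T-A$, and its norm $|\cdot|_\rho$ is at most $C\rho^{-A}|Z|_\rho$ for small $\rho$.
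\end{corollary}

\begin{proof}
Apply Lemma \ref{div} to $h=X\wedge Z$ and put $Y=\sigma g$. By \eqref{hom}, the field $Z-[X,Y]-\sigma s$ is of the form $\delta X$. The bounds on $Y$, $DY$ and $\sigma s$ follow from \eqref{sig2} and \eqref{der}. To bound $\delta$, divide the first component of $\delta X$ by $X(x)$, which is $U^{e+d\tau}$ times a convergent unit because $\ell(\tau)\neq0$.
\end{proof}

\section{Symmetries and formal equivalences}

\begin{lemma}\label{sym}
If $\ell$ is injective on $\Z^2$, there is no strict symmetry. If the chart is elliptic and $Y$ is a symmetry, then $g=X\wedge Y$ converges and $\omega/g$ is closed.
\end{lemma}

\begin{proof}
Let $\ell$ be injective and let $Y$ be a strict symmetry. Since $g=X\wedge Y$ is in $\ker L$, \eqref{L} forces $\lead g=\chi$. Write $Y$ as $U^\gamma D_{\ell'}$ plus terms of larger weight, with $\ell'\neq0$. Then $\nu(g)\geq w(\chi+\gamma)$, so $w(\gamma)\leq0$.

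If $w(\gamma)<0$, then $\ell'$ is proportional to $\ell$, since otherwise $\lead g=\chi+\gamma$. So $Y$ lowers the order of every non-zero element of $\mm$ by $|w(\gamma)|$. As $Y(\mm)\subset\mm$, iterating gives a contradiction. If $\gamma=0$, then $\ell'(\lead h)\neq0$ for $h=x$ or $h=f$. Hence $\nu(Y^jh)=\nu(h)$ for all $j$, which contradicts $Y^jh\in\mm^{j+1}$.

Now let the chart be elliptic. By \eqref{sig1}, $g'\mapsto X\wedge\sigma g'$ is a bijection of $I_T$. So $g=g_0+X\wedge\sigma g'$ with $g_0$ a polynomial and $g'\in I_T$. The element $L(X\wedge\sigma g')=-Lg_0$ of $I_{T'}$ converges, so $g'$ and $g$ converge by Lemma \ref{div}. Finally $d(\omega/g)=-g^{-2}Lg\;dx\wedge dy=0$.
\end{proof}

Fix $r_0\geq2$ such that $\mm^{r_0}\subset I_{T_0}$ and $\mm^{r_0}\hT\subset U^e\nn\Log$. This is possible by Lemma \ref{chart}(iii). The next lemma gives the uniqueness in Theorems \ref{A} and \ref{C}.

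\begin{lemma}\label{uniq}
There is an integer $r\geq r_0$ with the following property. Let $X_1,X_2\in\hT$ have the same $r$-jet as $X$, and let $(1+\delta)\phi^*X_1=X_2$ be a strict formal equivalence. Assume that $X$ has no strict symmetry, or that $\phi-\id\in\mm^{r_0}\hT$. Then either $X_1\wedge X_2=0$ or $\lead(X_1\wedge X_2)\in\Gamma+e$.
\end{lemma}

\begin{proof}
There is nothing to prove if $e=0$, so we assume $U^e\in\nn$. Write $\phi=\exp Y$ with $Y\in\mm^2\hT$. We first show that
\begin{equation}\label{along}
Y\in\hO X+\mm^{r_0}\hT=\hO X_1+\mm^{r_0}\hT.
\end{equation}
This is clear if $\phi-\id\in\mm^{r_0}\hT$. If $X$ has no strict symmetry, $L$ is injective on the ideal $J=X\wedge\mm^2\hT$. The closed subspaces $J_r=\{g\in J:Lg\in\mm^{r+1}\}$ then decrease and have zero intersection. In a projective limit of finite dimensional spaces, such a sequence tends to zero (Chevalley's lemma). So we can choose $r$ such that $J_r$ lies in the open ideal $X\wedge\mm^{r_0}\hT$.

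The operator $\phi^*=\exp(\ad_Y)$ preserves $\MM=\hO X+\mm^{r+1}\hT$. On $\hT/\mm^{r+1}\hT$ the operator $\ad_Y$ is nilpotent, hence is a polynomial in $\phi^*$. Thus $[Y,X]\in\MM$, and $X\wedge Y\in J_r$ by \eqref{hom}. This proves \eqref{along}.

It follows that $Y\in\nn\Log$ and $X_1\wedge Y\in I_{T_0}$. We have $X_1=U^eV$ with $V\in D_\ell+\nn\Log$, so \eqref{hom} and \eqref{leadL} hold for $X_1$. Therefore $X_1\wedge[Y,X_1]$ is zero or has its leading exponent in $\Gamma+e$.

Complete $V$ to a basis $(V,D)$ of $\Log$. Since $\ad_Y$ sends $\Log$ into $\nn\Log$, we can write
$$\ad_Y^jV=a_jV+b_jD\quad(j\geq1),\qquad[Y,D]=a'V+b'D,$$
with all coefficients in $\nn$. Then $b_{j+1}=a_jb_1+Y(b_j)+b'b_j$. So either all $b_j$ vanish, or $\nu(b_j)>\nu(b_1)$ for $j\geq2$. Now $X_2$ is a unit times $U^e\exp(\ad_Y)V$. Hence $X_1\wedge X_2$ and $X_1\wedge[Y,X_1]=U^{2e}b_1\,V\wedge D$ are both zero or have the same leading exponent.
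\end{proof}

\section{Convergent normal forms of foliations of Poincar\'e type}

By Lemmas \ref{ell} and \ref{sym}, Theorem \ref{A} is a consequence of the following statement, in which we use Notation \ref{not}.

\begin{theorem}\label{main}
Assume that the chart is elliptic. Let $T$ be large, and then $k$ large. Put
$$X_s=j^kX+\sigma s=j^kX+\sum_{i=1}^ns_i(f_i)Y_i.$$
Every holomorphic vector field with the same $k$-jet as $X$ is strictly analytically equivalent to some $X_s$ with $s_i\in\C\{z\}$. If $X$ has no strict symmetry, two distinct fields $X_s$ are not strictly formally equivalent.
\end{theorem}

\begin{proof}
Let $A$ be as in Corollary \ref{dec} and \eqref{sig2}, and let $\nu_0=\min(\nu(x),\nu(y))$. Choose $T$, and then $k\geq r$, such that
$$2(T-A)>T',\qquad T-A>\nu_0,\qquad I_{T-A}\subset\mm^{r+1},\qquad k\nu_0>T'+A.$$
In particular $T>2A$. Write $j^kX=X+Z_0$.

\emph{Existence.} Let $X+Z_1$ be the given field, with $Z_1\in\mm^{k+1}\hT$. We look for $\Phi=\id+Y$, $\delta$ and $s$ such that
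\begin{equation}\label{conj}
(1+\delta)\,D\Phi\cdot(X+W)=(X+Z_1)\circ\Phi,\qquad W=Z_0+\sigma s.
\end{equation}
Since $[X,Y]=DY\cdot X-DX\cdot Y$, this reads $[X,Y]+\delta X+\sigma s=Q$, where
\begin{multline*}
Q=(Z_1\circ\Phi-Z_0)+(X\circ\Phi-X-DX\cdot Y)\\
-DY\cdot W-\delta\big(W+DY\cdot(X+W)\big).
\end{multline*}
Take for $(Y,\delta,s)$ the image of a field $Z$ under the map of Corollary \ref{dec}. It is then enough to find a fixed point of $Z\mapsto Q$ in the complete metric space
$$\mathcal B=\{Z\in\OO_\rho^2:\nu(Z)\geq T',\ |Z|_\rho\leq\rho^{T'}\}.$$

For $Z\in\mathcal B$, each of $Y,DY,\delta,W$ has order at least $T-A$ and norm $O(\rho^{T-A})$, and is Lipschitz in $Z$ with constant $O(\rho^{-A})$. The components of $\Phi$ have norm $O(\rho^{\nu_0})$. Only the fixed convergent series $X$ and $Z_1$ are composed with $\Phi$, so these compositions can be computed and estimated in the Banach algebra $\OO_\rho$.

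The term $Z_1\circ\Phi-Z_0$ has order at least $(k+1)\nu_0$, norm $O(\rho^{(k+1)\nu_0})$ and Lipschitz constant $O(\rho^{k\nu_0-A})$. The other terms of $Q$ are at least quadratic in $Y,DY,\delta,W$. They have order at least $2(T-A)$, norm $O(\rho^{2(T-A)})$ and Lipschitz constant $O(\rho^{T-2A})$. So for small $\rho$ the map $Z\mapsto Q$ is a contraction of $\mathcal B$. At its fixed point, $Y$, $\delta$ and the $s_i$ converge by Lemma \ref{norm}. As $I_{T-A}\subset\mm^{r+1}$, the equivalence \eqref{conj} is strict.

\emph{Uniqueness.} Let $s\neq s'$. Both $X_s$ and $X_{s'}$ have the same $r$-jet as $X$, and
$$X_s\wedge X_{s'}=X\wedge\sigma(s'-s)+(Z_0+\sigma s)\wedge\sigma(s'-s).$$
The first term has leading exponent $\lead(s'-s)\in E$. The second has order at least $\nu(s'-s)+T-2A$, which is larger. So $\lead(X_s\wedge X_{s'})\notin\Gamma+e$, and Lemma \ref{uniq} shows that the two fields are not strictly formally equivalent.
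\end{proof}

\begin{remark}
The normalizing maps satisfy $\Phi-\id\in\mm^{r_0}\hT$. By Lemma \ref{uniq}, the normal form is unique for equivalences of this kind even when there are symmetries. Truncating a formal equivalence, we deduce that every holomorphic form which is formally equivalent to $\omega$ is analytically equivalent to it.
\end{remark}

\begin{remark}\label{count}
The number $n$ of free series has a simple meaning when $P$ is not a corner. In the initial coordinates, $\{v=0\}$ is then the strict transform of a separatrix $S$, and $x$ is a power of $u$ times a unit. So $\tau=(1,0)$, $e=(p,0)$ and $q=0$. All the $f_i$ are equal to $f$, and $n+1$ is the order of vanishing of $X$ on the normalization of $S$. For the foliations of \cite{Tr1}, with $S$ the $y$-axis branch, $n$ is the number of series in the radial part of Truong's formal normal form.
\end{remark}

\begin{example}
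Let $f=y^2-x^3$, $g=x^2-y^3$ and $\omega=g\,df+\alpha f\,dg$ with $\alpha\notin\R$. The separatrices are two transverse cusps, so $\omega$ is not topologically quasi-homogeneous. At the point where $\{f=0\}$ meets the divisor, take $x=u^2$ and $y=u^3\sqrt{1+v}$. Then $f=u^6v$, $\lambda=-6-4\alpha$ and $\Sigma=\{0,2,3,\dots\}$. On $\{v=0\}$ we have $X=u^6(1-u^5)\partial_u$, so $n=5$ and $\Sigma\setminus(\Sigma+5)=\{0,2,3,4,6\}$. Choose for $T'$ a multiple of $\nu(f)$. Every form with the same $k$-jet as $\omega$ is then strictly analytically equivalent to exactly one form
$$j^k\omega+f^N\big(s_1(f)+s_2(f)\,x+s_3(f)\,y+s_4(f)\,x^2+s_5(f)\,x^3\big)\,\eta,\qquad s_i\in\C\{z\},$$
where the integer $N$ and the polynomial form $\eta=i_{Y_f}(dx\wedge dy)$ are fixed.
\end{example}

\section{Versal deformations of foliations of Poincar\'e type}

\begin{proof}[Proof of Theorem \ref{B}]
We only use the ellipticity of the chart. By \eqref{leadL}, elements of $L(\hO)$ with distinct leading exponents in $E$ are independent modulo $L(I_{T_0})$. This subspace has finite codimension in $L(\hO)$, so there are finitely many such exponents. Take $T$ so large that none of them is in $E_T$. By \eqref{hom} and \eqref{sig1}, $\sigma(\EE_T)$ then meets $[X,\hT]+\hO X$ only in $0$. By Corollary \ref{dec}, there are polynomial fields $W_1,\dots,W_m$ such that
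\begin{equation}\label{sum}
\hT=\big([X,\hT]+\hO X\big)\oplus\sigma(\EE_T)\oplus\C W_1\oplus\dots\oplus\C W_m.
\end{equation}
Put $\theta_j=i_{W_j}(dx\wedge dy)$.

\emph{Existence.} Decompose according to \eqref{sum} each of the finitely many fields $M_\gamma\partial_x$, $M_\gamma\partial_y$ with $w(\gamma)<T'$. The decomposition can be made convergent: truncate its terms at a high order and apply Corollary \ref{dec} to the remainder. So, for every small $\rho$, we get a bounded linear map $Z\mapsto(Y,DY,\delta,s,c)$ on the whole of $\OO_\rho^2$, with
$$Z=[X,Y]+\delta X+N,\qquad N=\sigma s+\sum c_jW_j.$$
Let $X^t$ be the given deformation. Fix $\rho$ so small that its Taylor series converges, for small $t$, on a polydisc with radii larger than $|x|_\rho$ and $|y|_\rho$. The map
$$(Z,t)\mapsto(1+\delta)(\mathrm{Id}+DY)\cdot(X+N)-X^t\circ(\id+Y)\in\OO_\rho^2$$
is then holomorphic near $(0,0)$. It vanishes at $(0,0)$, and its derivative with respect to $Z$ at this point is the identity. The implicit function theorem gives a holomorphic zero $Z(t)$ with $Z(0)=0$. By Lemma \ref{norm}, the corresponding $Y,\delta,s_i,c_j$ are holomorphic in all their variables.

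\emph{Uniqueness.} Two normal families obtained from the same deformation satisfy
$$(1+\delta^t)(\Phi^t)^*(X+N^t)=X+\tilde N^t,\qquad\Phi^0=\id,\quad\delta^0=0.$$
We work with formal series in $t$. Suppose that such a relation holds with $\Phi^t\equiv\id$ and $\delta^t\equiv0$ modulo $(t)^j$, where $j\geq1$. Its terms of degree $j$ give $[Y_{(j)},X]+\delta_{(j)}X=\tilde N_{(j)}-N_{(j)}$. Both sides vanish by \eqref{sum}. If there is no symmetry, then $Y_{(j)}=hX$ with $h$ homogeneous of degree $j$ in $t$. The flow $\exp(-h(X+N^t))$ preserves $X+N^t$ up to a unit. Composing $\Phi^t$ with it, we get $\Phi^t\equiv\id$ modulo $(t)^{j+1}$, and the relation then forces $\delta^t\equiv0$ modulo $(t)^{j+1}$. By induction, $\tilde N^t=N^t$.
\end{proof}

\section{Convergent normal forms of foliations with a Brjuno saddle}

Let $P$ be a saddle with irrational Brjuno ratio. By Lemma \ref{sym} there is no strict symmetry. If the chart is elliptic, the two previous sections apply. Assume that it is not. The kernel of $\ell$ in $\R^2$ is then an irrational line through the interior of $\mathcal C$. Small divisors occur inside $\mathcal C$, but the denominators are big outside it.

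The Brjuno condition on $\ell$ is not affected by a change of basis of $\Z^2$. Brjuno's theorem \cite{Brj} states that a holomorphic vector field whose linear part is non-resonant and satisfies this condition is analytically linearizable. It applies to $U^{-e}X'$ for every holomorphic $X'$ with the same $r$-jet as $X$, and the linearization preserves the axes. So $X'$ has a first integral
$$H'=\ell_2\log u-\ell_1\log v+K',\qquad K'\in\nn\ \text{ convergent}.$$
It is unique because
\begin{equation}\label{leadX}
\lead X'(h)=\lead h+e\qquad\text{for }0\neq h\in\nn.
\end{equation}
By \eqref{init} and Lemma \ref{chart}(iii), we have
\begin{equation}\label{G}
dH'(Y)=G'\cdot(X'\wedge Y),\qquad G'=U^{-\chi}\times\text{(convergent unit)}.
\end{equation}
We write $H,K,G$ for these objects when $X'=X$, and $G_0U^{-\chi}$ for the leading term of $G$.

Put $T''=T-w(\chi)$. Since $\tau$ and $\beta$ lie in the open quadrant, for large $T$ all points of $\Gamma-e-\chi$ of weight at least $T''$ belong to $\N^2$. Then $\N^2$ is the disjoint union of
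\begin{align*}
\Delta&=\{\gamma\in\N^2:w(\gamma)<T''\text{ or }\gamma\in\Gamma-\chi\},\\
\Delta'&=E_T-e-\chi,\\
\Delta''&=\{\gamma\in\N^2:w(\gamma)\geq T''\text{ and }\gamma\notin\Gamma-e-\chi\}.
\end{align*}
The set $\Delta'$ consists of $n$ half-lines. All but finitely many lattice points in a small conic neighborhood of $\mathcal C\cap\ker\ell$ lie in $\Gamma-e-\chi$. Hence, for some $c>0$,
\begin{equation}\label{out}
|\ell(\gamma)|\geq c\,(1+|\gamma|)\qquad\text{for }\gamma\in\Delta''.
\end{equation}

\begin{proof}[Proof of Theorem \ref{C}]
We take $T$ large, in particular such that $\sigma(I_T)\subset\mm^{r+1}\hT$.

(i) Let $\tilde X=X+Z_1$ with $Z_1\in\mm^{k+1}\hT$, and let $\tilde H,\tilde K$ be associated with $\tilde X$. We have $\tilde X(\tilde K-K)=-Z_1(H)$. By \eqref{leadX}, we can choose $k$ such that $\nu(\tilde K-K)\geq2T$ for all such $Z_1$.

For $g\in I_T$ with $|g|_\rho\leq\rho^T$, put $Y=\sigma g$ and $\Phi=\id+Y$. The map $\Phi$ is the exponential of a formal field of $\mm^{r_0}\hT\subset\nn\Log$. So it lifts to a map $(u,v)\mapsto(u\exp\xi_1,v\exp\xi_2)$ with $\xi_1,\xi_2\in\nn$. By Lemma \ref{chart}(i), $\xi=(\xi_1,\xi_2)$ is determined by
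$$\langle d\tau,\xi\rangle=\log\frac{x\circ\Phi}x,\qquad\langle\beta,\xi\rangle=\log\frac{f\circ\Phi}f.$$
Thus $\xi$ converges. Since $f$ is a polynomial and $x,f$ are monomials in $u,v$, it differs from $(Y(u)/u,Y(v)/v)$ by terms which are at least quadratic in $Y$ and contain no derivative of $Y$. Expanding the fixed convergent series $K$ and using \eqref{G} and \eqref{sig2}, we get
$$\tilde H\circ\Phi-H=G\cdot(X\wedge\sigma g)+Q(g).$$
The remainder $Q(g)$, which includes $(\tilde K-K)\circ\Phi$, has order at least $2T-A$, norm $O(\rho^{2T-A})$ and Lipschitz constant $O(\rho^{T-A})$.

Let $\Pi$ be the projection onto the monomials whose exponents lie in $\Gamma-\chi$ and have weight at least $T''$. By \eqref{sig1}, the linear map $\Psi(g)=\Pi\big(G\cdot(X\wedge\sigma g)\big)$ sends $M_\gamma$ to $G_0U^{\gamma-\chi}$, up to terms of larger order and of norm $O(\rho^{w(\gamma-\chi)+w_0})$, uniformly in $\gamma$. As in Lemma \ref{div}, $\Psi$ is an isomorphism from $I_T$ onto the image of $\Pi$, and its inverse has norm $O(\rho^{w(\chi)})$. For $T$ large and $\rho$ small, $g\mapsto-\Psi^{-1}\Pi Q(g)$ is therefore a contraction of the ball $|g|_\rho\leq\rho^T$ of $I_T$. At its fixed point, $\tilde H\circ\Phi-H$ has order at least $T''$ and is killed by $\Pi$. So $\Phi^*\tilde X$, whose first integral is $\tilde H\circ\Phi$, is normal.

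(ii) Let $X_1,X_2$ be normal with $X_1\wedge X_2\neq0$. By \eqref{G},
$$X_1(K_2-K_1)=dH_2(X_1)=G_2\cdot(X_2\wedge X_1).$$
So $K_1\neq K_2$, and \eqref{leadX} gives
$$\lead(K_2-K_1)=\lead(X_1\wedge X_2)-e-\chi.$$
This exponent lies in $\Gamma-e-\chi$ and not in $\Delta$, hence in $\Delta'$. Thus $\lead(X_1\wedge X_2)\in E$, and by Lemma \ref{uniq} the two fields are not strictly formally equivalent. This also proves the injectivity in (iii).

(iii) It remains to prove surjectivity. Let $S$ be a convergent series supported by $\Delta'$. We look for a field $X+\sigma h$, with $h\in I_{T'}$, having a first integral $H+S+F$, with $F$ supported by $\Delta''$. By \eqref{G}, the equation is
\begin{equation}\label{real}
U^{-e}\big(X(F)+G\cdot(X\wedge\sigma h)\big)=-U^{-e}X(S)-U^{-e}(\sigma h)(S+F).
\end{equation}
Both sides take values in the space of series of $\RR$ of order at least $T''$. The left hand side is linear in $(F,h)$, and its initial part is
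$$U^\gamma\mapsto\ell(\gamma)U^\gamma\quad(\gamma\in\Delta''),\qquad M_\gamma\mapsto G_0U^{\gamma-e-\chi}\quad(\gamma\in\Gamma,\ w(\gamma)\geq T').$$
Every exponent of $\N^2$ of weight at least $T''$ appears exactly once among these images. Give the pairs $(F,h)$ the norm $\|F\|_\rho+\rho^{-w(e+\chi)}|h|_\rho$, and the target the norm $|\cdot|_\rho$. The proof of Lemma \ref{div}, with \eqref{out} in place of \eqref{big}, shows that the left hand side is an isomorphism whose inverse is bounded uniformly for small $\rho$.

The first term on the right of \eqref{real} has norm $O(\rho^{T''})$, and $\|S\|_\rho=O(\rho^{T''})$. The second term is bilinear in $(h,S+F)$, with norm at most $C\rho^{-A}|h|_\rho\|S+F\|_\rho$. Take $T''>A$, a condition which does not depend on $S$. For small $\rho$, the contraction principle then solves \eqref{real} in a ball of radius $O(\rho^{T''})$. The field $X+\sigma h$ is holomorphic by Lemma \ref{norm}. It is normal, and its image under the map of (iii) is $S$.
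\end{proof}

\end{document}
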